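\documentclass[10pt]{amsart}
\usepackage[margin=1.03in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newcommand{\h}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\bary}{bar}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Sextic differentials and counting triangulations of all types}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Sigma$ be a closed orientable hyperbolic surface of genus $g$. A single mapping class group orbit of triangulations of $\Sigma$ has on the order of $L^{6g-6}$ members of length at most $L$. We count infinitely many orbits at once, with no bound on the number of vertices. Define the positive curvature of a triangulation to be the sum of $6-\deg v$ over the vertices of degree less than $6$. For $p\le 5$, we prove that the number of isotopy classes of triangulations with positive curvature at most $p$ and length at most $L$ is
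\[ c\, L^{28g-28+4p} \]
up to a power saving error. For $p\geq 6$ the number is infinite. The constant $c$ is the Masur--Veech volume of a non-compact set of marked sextic differentials. Harmonic triangulations obey the same law with a strictly smaller constant.

We prove parallel results for quadrangulations and bicolored triangulations. In nonpositive curvature the three families are dual to non-elliptic webs of types $G_2$, $B_2$ and $A_2$, and the exponents $28g-28$, $20g-20$ and $16g-16$ are the dimensions of the three rank two Hitchin components.
\end{abstract}

\section{Introduction}

\paragraph*{\bf Counting one type} Fix a closed oriented hyperbolic surface $\Sigma$ of genus $g\ge 2$. Mirzakhani \cite{Mir08,Mir16} proved that the number of closed geodesics of length at most $L$ in a given mapping class group orbit is asymptotic to a multiple of $L^{6g-6}$. Erlandsson--Souto \cite{ES} and Rafi--Souto \cite{RS} recast and extended this theorem using geodesic currents, and Aougab--Athreya \cite{AA} carried it over to the orbit of a weighted triangulation. All of these counts are governed by the Thurston measure on the space of measured laminations. That measure, and the exponent $6g-6$, come from counting simple multicurves of \emph{all} types together.

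\paragraph*{\bf Counting all types} We ask the corresponding question for triangulations. A \emph{triangulation} is a cell decomposition $T$ of $\Sigma$ whose faces are triangles, considered up to isotopy. Loops and multiple edges are allowed. As in \cite{AA}, with unit weights, the \emph{length} $\ell_\Sigma(T)$ is the least total length of a map of the $1$-skeleton of $T$ to $\Sigma$ that is homotopic to the inclusion.

Some restriction on $T$ is needed, since a large part of a triangulation can be collapsed to a point at no cost. The right restriction is on the \emph{positive curvature}
\[ P(T)=\sum_{v}\max(0,\,6-\deg v). \]
Thus $P(T)=0$ means that every vertex has degree at least $6$. A bound on $P(T)$ does not limit the number of vertices, and it allows infinitely many mapping class group orbits.

\begin{Theorem}\label{thm:main}
Let $0\le p\le 5$. There are constants $c_p(\Sigma)>0$ and $\delta=\delta(g)>0$ such that
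\[ \#\{T: P(T)\le p,\ \ell_\Sigma(T)\le L\}=c_p(\Sigma)\,L^{28g-28+4p}\,\bigl(1+O(L^{-\delta})\bigr). \]
If $p\ge 6$, the left side is infinite for all large $L$. Both statements remain true, with the same constants, if only simplicial triangulations are counted.
\end{Theorem}

\paragraph*{\bf Harmonic triangulations} The homotopy class of the $1$-skeleton of $T$ contains a unique \emph{harmonic} map, which minimizes the sum of the squares of the edge lengths \cite{CdV,KT}. Let $\ell^h_\Sigma(T)$ be its total length. For simplicial $T$, Colin de Verdi\`ere \cite{CdV} showed that the harmonic map is an embedding. So the next theorem counts actual geodesic triangulations of $\Sigma$.

\begin{Theorem}\label{thm:harmonic}
Let $0\le p\le 5$. There is a constant $c^h_p(\Sigma)$ with $0<c^h_p(\Sigma)<c_p(\Sigma)$ such that
\[ \#\{T: P(T)\le p,\ \ell^h_\Sigma(T)\le L\}=c^h_p(\Sigma)\,L^{28g-28+4p}\,\bigl(1+O(L^{-\delta})\bigr). \]
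The same formula holds for simplicial triangulations.
\end{Theorem}

\paragraph*{\bf Three kinds of tilings} The proofs treat three families together. For $k\in\{3,4,6\}$ we define a \emph{$k$-tiling} of $\Sigma$, and the \emph{order} $m_v$ of a vertex, by the following table. In a bicolored triangulation the faces are black or white, and the two sides of each edge have different colors.
\[
\begin{array}{c|c|c|c|c}
k & \text{$k$-tiling} & m_v & \text{type} & \text{exponent for } p=0\\ \hline
3 & \text{bicolored triangulation} & \tfrac12\deg v-3 & A_2 & 16g-16\\
4 & \text{quadrangulation} & \deg v-4 & B_2 & 20g-20\\
6 & \text{triangulation} & \deg v-6 & G_2 & 28g-28
\end{array}
\]
Put $P(T)=\sum_v\max(0,-m_v)$, and define $\ell_\Sigma$ and $\ell^h_\Sigma$ as before. Making each face a unit equilateral triangle or a unit square turns $T$ into a Riemann surface with a $k$-differential $q_T$, which has order $m_v$ at $v$.

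Let $\Q$ be the space of isotopy classes of complex structures on $\Sigma$ equipped with a $k$-differential that has $p$ simple poles and only simple zeros. Its complex dimension is
\begin{equation}\label{eq:d} d=(k+1)(2g-2)+2p, \end{equation}
and it carries a Masur--Veech measure $\mu$. In Section \ref{sec:two} we define two continuous functions $F\le F^h$ on $\Q$. The first is an anisotropic total variation, minimized over maps to $\Sigma$ homotopic to the identity. The second is the same variation evaluated on the harmonic map.

\begin{Theorem}\label{thm:general}
Let $k\in\{3,4,6\}$ and $0\le p\le k-1$. Then
\[ 0<\mu\{F^h\le 1\}<\mu\{F\le1\}<\infty, \]
and there is $\delta=\delta(g)>0$ such that, among $k$-tilings with $P(T)\le p$,
\begin{align*}
\#\{T:\ell_\Sigma(T)\le L\}&=\mu\{F\le 1\}\,L^{2d}+O(L^{2d-\delta}),\\
\#\{T:\ell^h_\Sigma(T)\le L\}&=\mu\{F^h\le 1\}\,L^{2d}+O(L^{2d-\delta}).
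\end{align*}
\end{Theorem}

\paragraph*{\bf Normalizations} We normalize $\mu$ so that the differentials $q_T$ form a lattice of covolume one in period coordinates. The set $\Q$ is not divided by the mapping class group, and $\mu(\Q)$ is infinite even after bounding the area.

\paragraph*{\bf Analogies} Let $p=0$, and let $G$ be the split real group of the type shown in the table. Then $2d=(2g-2)\dim G$, just as $6g-6=(2g-2)\dim \mathrm{SL}_2$. The graphs dual to our tilings are non-elliptic webs in the sense of Kuperberg \cite{Kup}. Sikora--Westbury \cite{SW} use such webs to give bases of the rank two skein modules, where they play the role of simple multicurves. On the other side, by work of Loftin \cite{Lof} and Labourie \cite{Lab}, $\Q$ is identified with an open dense subset of the Hitchin component of $G$. So Theorem \ref{thm:general} is a rank two version of the count of all multicurves, with $\mu$ in place of the Thurston measure and $\mu\{F\le 1\}$ in place of Mirzakhani's function.

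\paragraph*{\bf Random triangulations} The proof also describes a typical member of the family. Write $t\cdot q$ for the result of multiplying all flat lengths in $q$ by $t$.

\begin{Cor}\label{cor:random}
Let $p\le5$, and choose $T$ uniformly among triangulations with $P(T)\le p$ and $\ell_\Sigma(T)\le L$.
\begin{enumerate}
\item With probability $1-O(L^{-\delta})$, $T$ is simplicial, has $p$ vertices of degree $5$ and $12g-12+p$ vertices of degree $7$, and all its other vertices have degree $6$.
\item As $L\to\infty$, $L^{-1}\cdot q_T$ converges in law to the normalized restriction of $\mu$ to $\{F\le 1\}$. In particular, the number of triangles is of order $L^2$.
\item There is $\eta>0$ such that, for large $L$, we have $\ell^h_\Sigma(T)\ge(1+\eta)\ell_\Sigma(T)$ with probability at least $\eta$.
\end{enumerate}
\end{Cor}

Part (3) contrasts with \cite[Corollary 1.3]{AA}, which asserts that within one orbit the ratio of the two lengths tends to $1$ in probability.

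\paragraph*{\bf Escape of mass} Counting lattice points in a compact part of $\Q$ is easy. The difficulty is that $\{F\le1\}$ is far from compact. A flat surface with a small subsurface has many short markings, so degenerate tilings are counted with large multiplicity. This effect can dominate. For instance, triangulations with a single vertex of degree other than $6$ lie in strata of real dimension at most $4g$, yet one orbit of them already grows like $L^{6g-6}$.

We encode the marking by a multicurve and pull it tight. It then runs many times along some saddle connections, which must therefore be short. Large multiplicities contribute free parameters to the count, and short saddle connections remove them. Proposition \ref{prop:key} uses the Gauss--Bonnet formula to show that, measured against the dimension of $\Q$, the loss always exceeds the gain.

\subsection{Connections to other work} The description of triangulations as lattice points goes back to Thurston \cite{Thu}. Engel--Smillie \cite{EnS}, Engel \cite{Eng}, Nguyen \cite{Ngu} and Koziarz--Nguyen \cite{KN} count tilings with prescribed singular vertices, up to homeomorphism and by number of faces. Those counts have no marking and no target surface. Integer coordinates for $\mathrm{SL}_3$-webs were constructed by Douglas--Sun \cite{DS} and Frohman--Sikora \cite{FS} on punctured surfaces, and by Sun--Wang \cite{SuW} on closed ones. They concern the case $k=3$, $p=0$, and we do not use them. Estimating the size of a degenerate locus one triangulation at a time follows Masur--Smillie \cite{MS}. For the convergence of discrete harmonic maps under refinement, see Gaster--Loustau--Monsaingeon \cite{GLM}; our estimates use the convexity argument of Korevaar--Schoen \cite{KS}. The proofs below do not rely on the results of \cite{AA}.

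\subsection{Outline} Section \ref{sec:prelim} sets up period coordinates and defines $F$ and $F^h$. Section \ref{sec:fine} compares these functions with the lengths of tilings. Section \ref{sec:mark} replaces markings by multicurves, and Section \ref{sec:rare} shows that degenerate tilings are rare. The counting theorems are proved in Section \ref{sec:count}.

\section{Preliminaries}\label{sec:prelim}

Fix $k\in\{3,4,6\}$ and $0\le p\le k-1$. Unless stated otherwise, a \emph{tiling} is a $k$-tiling with $P(T)\le p$. The constants $C,c>0$, and all implied constants, depend only on $\Sigma$ and may change from line to line. Exponents depend only on $g$.

\subsection{Flat structures} Let $\zeta=e^{2\pi i/k}$ and $\Lambda=\Z[\zeta]$. A \textbf{flat structure} $q$ is a complex structure on $\Sigma$ with a nonzero meromorphic $k$-differential having at most $p$ poles, counted with multiplicity. We consider it up to isotopy. Let $V$ be the set of zeros and poles, and let $m_v\ne0$ be the order at $v\in V$. Then $m_v>-k$ and $\sum m_v=k(2g-2)$, so $V$ is nonempty and of bounded size.

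Off $V$ there are charts in which $q=dz^k$, with transition maps $z\mapsto\zeta^jz+b$. They make $\Sigma$ into a Euclidean cone surface $M=M_q$, whose angle at $v$ is
\[ \theta_v=2\pi(1+m_v/k). \]
\emph{Holonomy} always means rotational holonomy. A \emph{saddle connection} is a straight segment that meets $V$ exactly in its endpoints, and $\sys(q)$ is the length of the shortest one.

Call $q$ \textbf{integral} if every saddle connection has displacement vector in $\Lambda$. In that case the standard tiling of $\C$ with vertex set $\Lambda$ pulls back to $M$. Hence $T\mapsto q_T$ is a bijection from tilings to integral flat structures.

\paragraph*{\bf Periods} A family of saddle connections with disjoint interiors extends to a triangulation $\Delta$ of $M$ by saddle connections, with vertex set $V$ \cite{MS}. Choose a chart on each triangle. The three side vectors of a triangle sum to zero, and two sides that are glued have vectors related by a factor $-\zeta^j$. The \emph{type} of $\Delta$ consists of the abstract triangulation, the orders $m_v$, and these factors. There are finitely many types.

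Choosing one side of each edge $e$, we obtain a point $z=(z_e)$ in the subspace $H_\Delta\subset\C^{\rm edges}$ cut out by the triangle equations. The points of $H_\Delta$ with coordinates in $\Lambda$ form a lattice $\Lambda_\Delta$. The type and the point $z$ determine $q$ up to homeomorphism, and $q$ is integral exactly when $z\in\Lambda_\Delta$.

For a set $G$ of edges of $\Delta$, let $\ttt(G)$ be the number of components $Z$ of $M\setminus G$ such that $Z\setminus V$ has trivial holonomy. Let $r(G)$ be the complex rank of the functionals $z_e$, $e\in G$, on $H_\Delta$.

\begin{lemma}\label{lem:rank}
We have $\dim H_\Delta=2g-2+|V|+\ttt(\emptyset)$ and $r(G)=|G|-\ttt(G)+\ttt(\emptyset)$.
\end{lemma}

\begin{proof}
Set $z_e=0$ for $e\in G$. A linear relation among the resulting triangle equations assigns a number to each triangle, and these numbers must be parallel across every edge not in $G$. So the relations form a space of dimension $\ttt(G)$, and the solutions form a space of dimension
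\[ \#\{\text{edges}\}-|G|-\#\{\text{triangles}\}+\ttt(G)=2g-2+|V|-|G|+\ttt(G). \]
Take $G=\emptyset$ for the first formula, and subtract for the second.
\end{proof}

\paragraph*{\bf The top stratum} The \textbf{deficiency} of $q$ is $D=d-\dim H_\Delta$. Since $\sum|m_v|\le k(2g-2)+2p$,
\begin{equation}\label{eq:def} \sum_{v\in V}(|m_v|-1)\le D+\ttt(\emptyset). \end{equation}
If $\ttt(\emptyset)=1$, every $m_v$ is a positive multiple of $k$, so $D\ge1$. It follows that $D\ge0$ always, with equality exactly when $q\in\Q$.

By Bertini's theorem, every complex structure on $\Sigma$ carries elements of $\Q$. The spaces $H_\Delta$ give charts on $\Q$, whose transition maps are linear and preserve the lattices (see \cite{Ngu}). We let $\mu$ be Lebesgue measure in these charts, with $\Lambda_\Delta$ of covolume one. Thus $\mu(t\cdot O)=t^{2d}\mu(O)$. Taking Riemann sums gives
\begin{equation}\label{eq:riemann} L^{-2d}\sum_{q_T\in\Q}\varphi(L^{-1}\cdot q_T)\longrightarrow\int\varphi\,d\mu\qquad\text{for all }\varphi\in C_c(\Q). \end{equation}

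\begin{lemma}\label{lem:discs}
Let $q\in\Q$ and $\sys(q)\ge R$. The open balls $B(v,R/2)$, $v\in V$, are disjoint embedded cones. Every point at distance at least $R/4$ from $V$ is the center of an embedded Euclidean disc of radius $cR$.
\end{lemma}

\begin{proof}
An overlap of the cones would give a path of length less than $R$ with ends in $V$, which tightens to a nonempty chain of saddle connections.

For the second claim, the disc of radius $R/4$ about the point is immersed. Suppose two points within $cR$ of its center have the same image. Then the immersion is invariant under a map $z\mapsto\zeta^jz+b$ taking one to the other. If $\zeta^j\neq1$ and $c$ is small, this map has a fixed point in the disc, which is impossible for an immersion. If $\zeta^j=1$, there is a flat cylinder of circumference at most $2cR$, and its boundary contains a saddle connection that is too short.
\end{proof}

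\subsection{Barycenters} A map to $\Sigma$ homotopic to the identity has a unique equivariant lift to $\h^2$. Midpoints, projections and barycenters of maps are always taken on these lifts. We use the convexity of the distance function of $\h^2$, and the inequality
\begin{equation}\label{eq:sturm} d(\bary\alpha,\bary\beta)\le\int d(x,y)\,d\pi(x,y), \end{equation}
valid for every coupling $\pi$ of compactly supported probability measures $\alpha$ and $\beta$ \cite[Theorem 6.3]{Stu}.

\subsection{Two lengths of a flat structure}\label{sec:two} Let $\Theta$ be the set of unoriented directions of the unit vectors in $\Lambda$. It has two elements if $k=4$ and three otherwise, and it is preserved by the transition maps. Let $M^\Theta$ be the space of pairs $(x,u)$ with $x\in M\setminus V$ and $u$ such a direction at $x$. Give each sheet of $M^\Theta$ the area measure divided by the covolume of $\Lambda$, and call the resulting measure $\nu$. All $L^s$ norms refer to $\nu$.

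A map $f:M\to\Sigma$ is \textbf{admissible} if it is continuous, homotopic to the identity, locally Lipschitz off $V$, and of finite Dirichlet energy. Put
\[ \partial f(x,u)=|df_x(u)|,\qquad E_s(f)=\int(\partial f)^s\,d\nu\quad(s=1,2). \]
Then $E_2$ is a fixed multiple of the Dirichlet energy. It is therefore minimized by the unique harmonic map $h=h_q$ from the underlying Riemann surface to $\Sigma$ that is homotopic to the identity \cite{EeS,Har}.

\begin{Def}
The \textbf{length} and the \textbf{harmonic length} of $q$ are
\[ F(q)=\inf\{E_1(f): f\text{ admissible}\},\qquad F^h(q)=E_1(h_q). \]
\end{Def}

Clearly $F\le F^h$, and both functions are multiplied by $t$ when $q$ is replaced by $t\cdot q$.

\section{Lengths of fine tilings}\label{sec:fine}

A \emph{realization} of a tiling $T$ is a map of its $1$-skeleton to $\Sigma$, homotopic to the inclusion, with geodesic edges. We write $l_e$ for the length of the image of an edge $e$. Barycenters let us pass between realizations and admissible maps.

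\begin{lemma}\label{lem:interp}
For every realization of $T$, there are an admissible map $f$ on $M_{q_T}$ and a function $\psi\ge\partial f$ with $\|\psi\|_1=\sum l_e$ and $\|\psi\|_2^2\le\sum l_e^2$. In particular,
\[ F(q_T)\le\ell_\Sigma(T)\le\ell^h_\Sigma(T). \]
\end{lemma}

\begin{proof}
Let $y_i\in\h^2$ be the images of the corners of a tile. On that tile set $f(x)=\bary\sum_i\varphi_i(x)\delta_{y_i}$, where the $\varphi_i$ are barycentric coordinates on a triangle and bilinear coordinates on a square. These definitions agree along edges.

Moving $x$ by $t$ in a direction $u\in\Theta$ transfers total mass $t$ along the sides parallel to $u$. By \eqref{eq:sturm}, $\partial f\le\psi$, where $\psi(x,u)$ is $l_e$ for the side $e$ parallel to $u$ in a triangle, and is the linear interpolation between the two such lengths in a square. The coefficient of each $l_e$ in $\psi$ has integral $1$. This gives the first norm, and Jensen's inequality gives the second.
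\end{proof}

For the rest of this section, $q\in\Q$ and $\sys(q)\ge R\ge R_0$, where $R_0$ is a large constant. Set $\kappa=\area(M_q)^{1/2}/R$, so that $\kappa\ge c$.

\begin{lemma}\label{lem:sample}
Suppose $q=q_T$, and let $f$ be admissible and constant on $B(v,2)$ for each $v\in V$. Then $T$ has a realization with $\sum l_e^s\le E_s(f)$ for $s=1,2$.
\end{lemma}

\begin{proof}
Send each vertex of $T$ to the barycenter of the image under $f$ of normalized area on its Voronoi cell. If an edge $e$ has an endpoint in $V$, then $l_e=0$. Otherwise, translation along $e$ carries the cell of one endpoint to the cell of the other without meeting $V$. By \eqref{eq:sturm}, $l_e\le\int\partial f\,d\nu_e$, where $\nu_e$ is the probability measure on $M^\Theta$ swept out by this translation, in the direction of $e$.

Translates of the Voronoi cell by $\Lambda$ tile the plane. Hence $\sum_e\nu_e=\nu$ outside the balls $B(v,2)$, and $\partial f$ vanishes inside them. Apply Jensen's inequality and sum over $e$.
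\end{proof}

\begin{lemma}\label{lem:harm}
The harmonic map satisfies $E_2(h)\le C(F^h(q)/R)^2$. For $v\in V$, the energy of $h$ on $B(v,3)$ is at most $CR^{-3/2}E_2(h)$, and the lifted image of this ball has diameter at most $CR^{-3/4}E_2(h)^{1/2}$.
\end{lemma}

\begin{proof}
Since the target is negatively curved, Bochner's formula shows that $|dh|$, computed in any conformal coordinate, is subharmonic.

On the cone $B(v,R/2)$, use the conformal coordinate $w$ with $|w|=(2\,d(v,\cdot)/R)^{2\pi/\theta_v}$. Here $4\pi/3\le\theta_v\le8\pi/3$. Write $|dh|_w$ for the norm in this coordinate. Its supremum over $|w|\le3/4$ is at most a constant times its integral over $7/8<|w|<1$. Thus
\[ \sup_{|w|\le3/4}|dh|_w\le C\min\bigl(F^h(q)/R,\ E_2(h)^{1/2}\bigr). \]
The ball $B(v,3)$ lies in $|w|\le(6/R)^{3/4}$, which gives the last two claims.

The ball $B(v,R/4)$ lies in $|w|\le3/4$, so it carries energy at most $C(F^h(q)/R)^2$. Outside these balls, Lemma \ref{lem:discs} and the mean value inequality give $\partial h\le CF^h(q)/R^2$. Multiplying by $\partial h$ and integrating bounds the remaining energy.
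\end{proof}

\begin{lemma}\label{lem:convex}
Let $f$ be admissible, and suppose $\psi\ge\partial f$ and $\|\psi\|_2^2\le(1+\eta)E_2(h)$. Then
\[ \|\psi\|_1=F^h(q)\bigl(1+O(\kappa\sqrt\eta)\bigr). \]
\end{lemma}

\begin{proof}
The pointwise midpoint of $f$ and $h$ is admissible, and its directional derivatives are at most $\frac12(\psi+\partial h)$. Since $h$ minimizes energy,
\[ E_2(h)\le\tfrac14\|\psi+\partial h\|_2^2=\tfrac12\|\psi\|_2^2+\tfrac12E_2(h)-\tfrac14\|\psi-\partial h\|_2^2. \]
So $\|\psi-\partial h\|_2^2\le2\eta E_2(h)$. Now use the Cauchy--Schwarz inequality and Lemma \ref{lem:harm}.
\end{proof}

\begin{Prop}\label{prop:approx}
Let $q\in\Q$ and $\sys(q)\ge R\ge R_0$.
\begin{enumerate}
\item If $q=q_T$, then
\[ \ell_\Sigma(T)=F(q)\bigl(1+O(R^{-1})\bigr),\qquad\ell^h_\Sigma(T)=F^h(q)\bigl(1+O(\kappa R^{-3/4})\bigr). \]
\item Let $q,q'$ be given by points of the same space $H_\Delta$, with the same marking. Suppose the affine maps between corresponding triangles have linear parts within $\eta\le\frac12$ of the identity. Then
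\[ F(q')=F(q)\bigl(1+O(\eta)\bigr),\qquad F^h(q')=F^h(q)\bigl(1+O(\kappa\sqrt\eta)\bigr). \]
\end{enumerate}
In particular, $F$ and $F^h$ are continuous on $\Q$.
\end{Prop}

\begin{proof}
(1) Suppose an admissible map $f$ sends $B(v,3)$ into a ball of radius $\rho$ about $o\in\h^2$. We \emph{flatten} $f$ at $v$ as follows. Replace $f(x)$ by the point a fraction $\chi(x)$ of the way from $o$ to $f(x)$, where $\chi$ is $1$-Lipschitz, equal to $0$ on $B(v,2)$, and equal to $1$ off $B(v,3)$. This changes $f$ only on $B(v,3)$, where it increases $\partial f$ by at most $\rho$.

Let $f$ be any admissible map. About each $v\in V$ there is a circle, of radius between $R/4$ and $R/2$, whose image has length at most $\rho=CE_1(f)/R$. Inside this circle, compose $f$ with the nearest point projection to the ball of radius $\rho$ about a point of that image. This does not increase $\partial f$. Then flatten at $v$. The new map has $E_1\le(1+C/R)E_1(f)$. Lemmas \ref{lem:sample} and \ref{lem:interp} give the first formula.

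Next flatten $h$ at each $v\in V$. By Lemma \ref{lem:harm}, the new map has $E_2\le(1+CR^{-3/2})E_2(h)$. By Lemma \ref{lem:sample}, the same bound holds for $\sum l_e^2$ in the harmonic realization of $T$. Apply Lemma \ref{lem:interp} to that realization, and then Lemma \ref{lem:convex}.

(2) Let $\Psi:M_q\to M_{q'}$ be the piecewise affine map. The directions in $\Theta$ span the plane, so $E_s(f\circ\Psi)=(1+O(\eta))E_s(f)$ for all admissible $f$ on $M_{q'}$ and $s=1,2$. This proves the first formula. It also shows that
\[ E_2(h_{q'}\circ\Psi)\le(1+C\eta)E_2(h_{q'})\le(1+C\eta)^2E_2(h_q). \]
Apply Lemma \ref{lem:convex} with $\psi=\partial(h_{q'}\circ\Psi)$. Continuity on all of $\Q$ follows by rescaling.
\end{proof}

\section{From markings to multicurves}\label{sec:mark}

In this section $q$ is an arbitrary flat structure, not necessarily in $\Q$. A \emph{multicurve} is an isotopy class of embedded closed $1$-manifolds in $\Sigma$ with essential components, some of which may be parallel. Let $|\lambda|_q$ be the infimum of the flat lengths of embedded representatives of $\lambda$.

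If two transverse multicurves are not in minimal position, they bound an innermost bigon \cite[\S1.2]{FM}. Exchanging its two sides preserves total length and both isotopy classes. So any two multicurves $\lambda,\lambda'$ have representatives in minimal position with total length arbitrarily close to $|\lambda|_q+|\lambda'|_q$.

\begin{lemma}\label{lem:short}
For each essential simple closed curve $\alpha$ there is $C_\alpha$ such that $|\alpha|_q\le C_\alpha F(q)$ for all $q$.
\end{lemma}

\begin{proof}
Foliate an annular neighborhood of $\alpha$ in $\Sigma$ by curves $\alpha_t$. Let $f$ be admissible. After approximation we may assume it is smooth. By Sard's theorem and the coarea formula, some $f^{-1}(\alpha_t)$ is an embedded $1$-manifold of length at most $C_\alpha E_1(f)$. As $f$ is homotopic to the identity, each component is inessential or isotopic to $\alpha$. If all were inessential, a curve crossing $\alpha$ essentially could be homotoped off them, and its image would miss $\alpha_t$. So some component is isotopic to $\alpha$.
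\end{proof}

Fix a pants decomposition $\gamma_1,\dots,\gamma_{3g-3}$ of $\Sigma$. Fix also simple curves $\delta_i$, where $\delta_i$ is disjoint from $\gamma_j$ for $j\neq i$ and crosses $\gamma_i$ the least possible positive number of times. The family $\mathcal C=\{\gamma_i,\delta_i\}$ fills $\Sigma$. The next lemma is where the hypothesis $p<k$ controls the geometry.

\begin{lemma}\label{lem:diam}
We have $\area(M_q)\le CF(q)^2$ and $\diam(M_q)\le CF(q)$.
\end{lemma}

\begin{proof}
Choose representatives of the curves in $\mathcal C$ in general position, with total length at most $CF(q)$. Their union $Y$ is connected and meets every essential curve, so its complementary regions are discs.

Alexandrov's isoperimetric inequality \cite[\S2.2]{BZ} says that a disc with area $A$, perimeter $\Pi$ and total positive curvature $\omega<2\pi$ satisfies $\Pi^2\ge2(2\pi-\omega)A$. Here $\omega\le2\pi p/k\le5\pi/3$, so $\Pi\ge c\sqrt A$. This bounds the area of $M_q$.

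Let $A(t)$ be the area of the set $\{x:d(x,Y)>t\}$. The components of this set are again discs. The coarea formula and the same inequality give $A'(t)\le-c\sqrt{A(t)}$ for almost every $t$. So $A(t)=0$ for $t\ge C\sqrt{A(0)}$, and every point is within $CF(q)$ of $Y$.
\end{proof}

Let $\mathcal T(L)$ be the set of tilings with $F(q_T)\le L$. We now discard the marking and keep only a multicurve. The idea is to record twist parameters as multiplicities.

\begin{Prop}\label{prop:encode}
One can assign to each $T\in\mathcal T(L)$ a multicurve $\lambda_T$ with $|\lambda_T|_{q_T}\le CL$, in such a way that each mapping class group orbit of pairs $(T,\lambda)$ contains at most $C$ of the pairs $(T,\lambda_T)$.
\end{Prop}

\begin{proof}
Let $\mathcal D\cong\Z^{3g-3}$ be the group generated by the Dehn twists about the $\gamma_i$. It acts freely on tilings, since a tiling has finite stabilizer. The numbers $|\gamma_i|_{q_T}$ are constant on each $\mathcal D$-orbit.

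Suppose $T,T'\in\mathcal T(L)$ differ by $(t_i)\in\mathcal D$. We claim that
\begin{equation}\label{eq:twist} |t_i|\,|\gamma_i|_{q_T}\le CL. \end{equation}
By Lemma \ref{lem:short} for $T$ and $T'$, both $\delta_i$ and its image under a $|t_i|$-fold twist about $\gamma_i$ have $q_T$-length at most $CL$. Put these two curves in minimal position, with total length at most $CL$. They lie in a one-holed torus or a four-holed sphere. In the linear model of that subsurface, where $\gamma_i$ is vertical, they have slopes $0$ and $\pm t_i$ in the first case, and $0$ and $\pm2t_i$ in the second. One of the two coherent ways of resolving their crossings gives $|t_i|$ copies of $\gamma_i$ in the first case, and $2|t_i|$ copies in the second (see \cite{Luo}). Resolving does not increase length, so \eqref{eq:twist} follows.

Identify each $\mathcal D$-orbit that meets $\mathcal T(L)$ with $\Z^{3g-3}$. Choose the origin so that the least value of each coordinate on $\mathcal T(L)$ is $1$. If $T$ has coordinates $(a_i)$, put $\lambda_T=\sum a_i\gamma_i$. By \eqref{eq:twist}, Lemma \ref{lem:short} and bigon removal, $|\lambda_T|_{q_T}\le CL$.

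Suppose a mapping class takes $(T,\lambda_T)$ to $(T',\lambda_{T'})$. Then it preserves the pants decomposition, and $\mathcal D$ has finite index in the group of such classes. The coset of $\mathcal D$ containing the mapping class determines both the $\mathcal D$-orbit of $T'$ and the multicurve $\lambda_{T'}$. Together these determine $T'$.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $F(q)\le L$. Let $G$ be a family of saddle connections with disjoint interiors and total length at most $CL$. Then $G$ extends to a triangulation $\Delta$ by saddle connections of length at most $C'L$, where $C'$ depends only on $C$ and $\Sigma$.
\end{lemma}

\begin{proof}
Cut $M$ along $G$. Let $\rho$ be the sum of $\diam M$ and the total length of $G$. Every point of the cut surface is within distance $\rho$ of $V$: follow a shortest path in $M$ until it meets $G$, and then follow $G$. Hence every path in the cut surface with ends in $V$ is homotopic there to a concatenation of such paths of length at most $3\rho$. Replace each of these by a shortest path in its homotopy class. We obtain a concatenation of saddle connections of length at most $3\rho$, none of which crosses $G$.

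If some such saddle connection is not in $G$, add it and start again. This can happen only a bounded number of times. When the process stops, each piece of the cut surface has no singular point in its interior, and its boundary is connected and carries its fundamental group. So each piece is a flat disc, whose perimeter is $O(L)$ by Lemma \ref{lem:diam}. Triangulate these discs by saddle connections. A flat disc is CAT(0), so each diagonal is no longer than the perimeter.
\end{proof}

\section{Degenerate tilings are rare}\label{sec:rare}

\subsection{Tight diagrams} A \textbf{diagram} on $M$ consists of a graph $G$ of saddle connections with disjoint interiors, a positive integer $w_e$ for each $e\in G$, and a matching at each vertex of $G$. We draw $w_e$ parallel strands along $e$. The matching joins the ends of the strands in pairs, by disjoint chords in a small disc about the vertex. These chords are called \emph{turns}. A diagram describes an embedded $1$-manifold, and its length is $\sum w_e|e|$.

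\begin{lemma}\label{lem:tight}
Every multicurve $\lambda$ has a diagram of length $|\lambda|_q$ with the following properties.
\begin{enumerate}
\item[(a)] Every turn makes an angle of at least $\pi$ on both sides.
\item[(b)] No component of $M\setminus G$ is a flat cylinder without interior singular points, all of whose corners have angle $\pi$ and are spanned by turns.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an embedded representative that avoids $V$, and pull it tight in $M\setminus V$. Push any closed geodesics that miss $V$ to one boundary of their maximal cylinder. Disjoint simple curves do not come to cross in this process, so we obtain a diagram of no greater length. There are finitely many diagrams of bounded length, and each is a limit of embedded representatives. So a shortest diagram for $\lambda$ exists and has length $|\lambda|_q$.

Suppose a turn in a shortest diagram makes an angle less than $\pi$ on one side. An innermost turn on that side has the same property. Cutting that corner gives a shorter embedded representative, which is impossible. This proves (a).

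Designate one boundary circle of each maximal flat cylinder as its top. Among shortest diagrams, choose one with the fewest components that run once around the top of a cylinder. If (b) failed, the outermost strands along the two boundary circles of that cylinder would close up to form two components. Slide the one at the top across to the bottom. This preserves length. The new component has angles $\theta_v-\pi\ne\pi$ on its other side, so it is not the top of another cylinder. This contradicts our choice.
\end{proof}

We call such a diagram \textbf{tight}. By (a), every vertex $v$ of $G$ has $\theta_v\ge2\pi$, so $m_v\ge1$. Also, no turn joins a half-edge to itself.

\paragraph*{\bf The track of a diagram} We associate to a tight diagram a graph $\tau$. Its vertices, called \emph{switches}, are the half-edges of $G$. Its \emph{branches} are the edges of $G$, together with the pairs of half-edges joined by at least one turn. Each branch $b$ has a positive integer weight $x_b$, the number of strands on it. At each switch, the weight of the edge equals the sum of the weights of the other branches. The graph $G$, the track $\tau$ and the weights determine the diagram.

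For a set $\sigma$ of branches, let $\rho(\sigma)$ be the dimension of the space of real solutions of the switch equations that vanish outside $\sigma$. Let $G_\sigma\subset G$ be the set of edges in $\sigma$. Call $\sigma$ \textbf{balanced} if, at every switch that it meets, it contains the edge and at least one other branch.

\subsection{The basic inequality} Extend $G$ to a triangulation $\Delta$. Recall the rank $r$ and the deficiency $D$ from Section \ref{sec:prelim}.

\begin{Prop}\label{prop:key}
If $\sigma$ is a nonempty balanced set of branches of a tight diagram, then
\[ \rho(\sigma)\le2r(G_\sigma)+2D-1. \]
\end{Prop}

\begin{proof}
In this proof, \emph{corners} are those of the graph $G_\sigma$.

\smallskip\noindent\emph{Step 1: weights.} At a vertex $v$ of $G_\sigma$, mark the half-edges of $G_\sigma$ on the boundary of a disc. Draw one chord for each branch of $\sigma$ joining two of them. The chords do not cross, and since $\sigma$ is balanced, every marked point lies on a chord. The regions into which the chords cut the disc form a tree.

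A leaf of this tree is bounded by one chord and one corner. Call such a corner \emph{smooth}. By (a), its angle is at least $\pi$. Let $j_v\ge2$ be the number of smooth corners at $v$. Let $I_v$ be the first Betti number of the graph of chords, which is the number of regions bounded by chords alone. These regions have degree at least three in the tree, so
\begin{equation}\label{eq:leaves} I_v\le j_v-2. \end{equation}

For a component $Y$ of $G_\sigma$, let $E_Y$ and $V_Y$ be its numbers of edges and vertices. Let $I_Y$ and $m_Y$ be the sums of $I_v$ and $m_v$ over its vertices. Then $m_Y\ge1$. Also $E_Y\ge V_Y$, because each vertex has degree at least two.

Each branch occurs in two switch equations, with coefficients $\pm1$. So the switch equations of a connected subgraph of $\tau$ satisfy at most one linear relation, and $\rho(\sigma)$ is at most the first Betti number of $\sigma$. We obtain $G_\sigma$ from $\sigma$ by collapsing the components of the graphs of chords and then identifying some vertices. Hence
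\begin{equation}\label{eq:rho} \rho(\sigma)\le\sum_Y(E_Y-V_Y+1+I_Y). \end{equation}

\smallskip\noindent\emph{Step 2: angles.} Define the \emph{excess} of a corner of angle $\theta$ to be $\theta-\pi$ if the corner is smooth, and $\theta$ otherwise. It is nonnegative, and it vanishes only for smooth corners of angle $\pi$. By \eqref{eq:leaves}, the total excess at $v$ is
\begin{equation}\label{eq:excess} \theta_v-\pi j_v\le\pi\Bigl(\frac{2m_v}{k}-I_v\Bigr). \end{equation}

Let $Z$ be a component of $M\setminus G_\sigma$ that has trivial holonomy and contains no point of $V$. Along each boundary circle of $Z$, the sum of $\theta-\pi$ over the corners lies in $2\pi\Z$. So the total excess of each boundary circle is a multiple of $\pi$.

We claim that some boundary circle of $Z$ has nonzero excess. Otherwise all corners of $Z$ are smooth with angle $\pi$, and by Gauss--Bonnet $Z$ is a flat cylinder. An edge of $G$ lying in $Z$ would end inside one of these corners. A turn leaving that end cannot cross the turn that spans the corner, so it makes an angle less than $\pi$. This contradicts (a). Thus $Z$ is a component of $M\setminus G$, which contradicts (b) and proves the claim.

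Assign each such $Z$ to a component $Y$ of $G_\sigma$ containing one of its boundary circles of excess at least $\pi$. Let $\ttt_Y$ be the number of regions assigned to $Y$. Summing \eqref{eq:excess} over the vertices of $Y$ gives $\ttt_Y+I_Y\le2m_Y/k<m_Y$, since $k\ge3$. These quantities are integers, so
\begin{equation}\label{eq:tY} \ttt_Y+I_Y\le m_Y-1. \end{equation}

\smallskip\noindent\emph{Step 3: periods.} Every other component counted by $\ttt(G_\sigma)$ contains a point $v\in V$ that is not on $G_\sigma$. The holonomy around $v$ is trivial, so $m_v\ge k$ and $|m_v|-1\ge1$. Lemma \ref{lem:rank} and \eqref{eq:def} therefore give
\[ r(G_\sigma)+D\ \ge\ |G_\sigma|-\ttt(G_\sigma)+\sum_{v\in V}(|m_v|-1)\ \ge\ \sum_Y(E_Y-\ttt_Y+m_Y-V_Y). \]
Combining this with \eqref{eq:rho} and \eqref{eq:tY}, we get
\[ 2r(G_\sigma)+2D-\rho(\sigma)\ \ge\ \sum_Y\bigl(E_Y-V_Y+2m_Y-2\ttt_Y-I_Y-1\bigr)\ \ge\ \sum_Y(E_Y-V_Y+1)\ \ge\ 1. \qedhere \]
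\end{proof}

\subsection{Summing over scales}

\begin{Theorem}\label{thm:rare}
We have $\#\mathcal T(L)=O(L^{2d})$. Moreover, there is $a>0$ such that, for $L\ge2$ and $1/L\le\eps\le1$,
\[ \#\{T\in\mathcal T(L): q_T\notin\Q\ \text{ or }\ \sys(q_T)<\eps L\}=O(\eps^aL^{2d}). \]
\end{Theorem}

\begin{proof}
For $T\in\mathcal T(L)$, choose a tight diagram of the multicurve $\lambda_T$ from Proposition \ref{prop:encode}. Extend its graph to a triangulation $\Delta$ by Lemma \ref{lem:complete}. There are finitely many possibilities for the type of $\Delta$ together with $G$ and $\tau$, so we fix one that occurs. By Proposition \ref{prop:encode}, it suffices to count the resulting pairs $(z,x)$, where $z\in\Lambda_\Delta$ is the period vector and $x$ is the weight vector. They satisfy
\[ 1\le|z_e|\le CL\quad\text{for all }e,\qquad x_e|z_e|\le CL\quad\text{for }e\in G. \]
Let $K\geq2$ be an upper bound, depending only on $g$, for the number of branches.

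\smallskip\noindent\emph{One dyadic block.} Fix the integers $n_b=\lfloor\log_2x_b\rfloor$, and let $J$ be the largest of them. Then $2^J\le CL$. Put $n_e=0$ for edges of $\Delta$ outside $G$. For $1\le i\le J$, let $\sigma_i$ be the nonempty set of branches with $n_b\ge i$. Write $\rho_i=\rho(\sigma_i)$ and $r_i=r(G_{\sigma_i})$.

Choose a set of branches whose weights are coordinates on the solution space of the switch equations. Do this greedily, in order of increasing $n_b$. Exactly $\rho_i$ of the chosen branches then have $n_b\ge i$. So there are at most $C\prod_i2^{\rho_i}$ possibilities for $x$.

Likewise choose edges whose periods are coordinates on $H_\Delta$, greedily in order of decreasing $n_e$. Exactly $r_i$ of them have $n_e\ge i$. Each $z_e$ is a nonzero point of $\Lambda$ with $|z_e|\le CL2^{-n_e}$. So there are at most $CL^{2d-2D}\prod_i2^{-2r_i}$ possibilities for $z$.

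If no weight lies in $[2^i/K,2^i)$, the switch equations show that $\sigma_i$ is balanced. Then $\rho_i-2r_i\le2D-1$ by Proposition \ref{prop:key}. Only boundedly many indices $i$ fail this condition, and each contributes a bounded factor. So the number of pairs in the block is at most $CL^{2d-2D}2^{J(2D-1)}$. There are at most $(J+1)^K$ blocks with a given $J$. Hence the number of pairs with a given $J$ is at most
\begin{equation}\label{eq:J} C\,(J+1)^K\,2^{-J}\,(2^J/L)^{2D}\,L^{2d}. \end{equation}
Summing over $J$ gives $O(L^{2d})$ if $D=0$, and $O(L^{2d-1/2})$ if $D\ge1$. This proves the first claim and disposes of the tilings outside $\Q$.

\smallskip\noindent\emph{Short saddle connections.} Now let $D=0$, and put $W=\eps^{-1/(4K)}$. By \eqref{eq:J}, the pairs having some weight larger than $W$ number $O(W^{-1/2}L^{2d})$. At most $W^K$ weight vectors remain.

A saddle connection is at least as long as an altitude of the triangle of $\Delta$ in which it starts. So if $\sys(q_T)<\eps L$, some triangle has area at most $C\eps L^2$. The area of that triangle is a nonzero real quadratic form on $H_\Delta$. Choose a lattice vector on which the form does not vanish. On each line in that direction, the form is at most $C\eps L^2$ in absolute value at $O(\sqrt\eps L)$ lattice points. Thus there are $O(\sqrt\eps L^{2d})$ possibilities for $z$. The total is
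\[ O\bigl((W^{-1/2}+W^K\sqrt\eps)L^{2d}\bigr), \]
and we may take $a=1/(8K)$.
\end{proof}

\begin{Cor}\label{cor:vol}
We have $\mu\{F\le1\}<\infty$, and $\mu\{F\le1,\ \sys<\eps\}=O(\eps^a)$ for $0<\eps\le1$.
\end{Cor}

\begin{proof}
The sets $\{F<2\}$ and $\{F<2,\ \sys<\eps\}$ are open in $\Q$. Apply \eqref{eq:riemann} to functions $0\le\varphi\le1$ supported in them, and use Theorem \ref{thm:rare}.
\end{proof}

\section{The main counting result}\label{sec:count}

Let $(\mathcal L,\mathcal F)$ be either $(\ell_\Sigma,F)$ or $(\ell^h_\Sigma,F^h)$. We take $\eps$ to be a small negative power of $L$, chosen at the end, and put
\[ \eta=\eps^{-2}L^{-1/2},\qquad\Omega(t)=\{q\in\Q:\sys(q)\ge\eps L,\ \mathcal F(q)\le t\}\qquad(L/2\le t\le2L). \]
On $\Omega(2L)$ we have $F\le2L$. So Proposition \ref{prop:approx} applies with $R=\eps L$, and $\kappa\le C/\eps$ by Lemma \ref{lem:diam}.

\subsection{Lattice points in the thick part} Each $q\in\Q$ has a canonical Delaunay decomposition \cite[\S4]{MS}. Its faces are convex polygons with vertices in $V$, each inscribed in an immersed disc with no singular point inside. Every shortest saddle connection is one of its edges.

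Put $q$ and $q'$ in the same \emph{cell} if a homeomorphism isotopic to the identity matches their decompositions, orders and holonomies. The cells partition $\Q$, and they fall into finitely many mapping class group orbits. For each cell, subdivide the polygons in a fixed way to obtain a triangulation $\Delta$.

A cellular automorphism that is isotopic to the identity is trivial. So the cell is identified with $U/\langle\zeta\rangle$, where $U\subset H_\Delta$ is a semialgebraic cone. The conditions defining $U$ are that the triangles be positively oriented, that the cone angles be the given ones, and that the in-circle determinants have the given signs.

\begin{lemma}\label{lem:cells}
For $q\in\Omega(2L)$, the triangles of $\Delta$ have sides at most $CL$ and altitudes at least $c\eps^2L$. There is $b>0$ such that $\Omega(2L)$ meets $O(\eps^{-b})$ cells.
\end{lemma}

\begin{proof}
The circumradius of each triangle is at most $\diam M_q\le CL$, and its sides are at least $\eps L$. An altitude equals the product of the two adjacent sides divided by twice the circumradius. This proves the first claim.

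It follows that the piecewise affine map from $M_q$ to the unit equilateral model of $\Delta$ is $C\eps^{-2}L^{-1}$-Lipschitz. By Lemma \ref{lem:short}, the curves of $\mathcal C$ have length at most $C\eps^{-2}$ in that model. There are finitely many models, and in each the number of simple closed curves of bounded length grows at most polynomially \cite{BS,Mir08}. Since $\mathcal C$ fills, its image determines the marking up to bounded ambiguity.
\end{proof}

\begin{Prop}\label{prop:thick}
For $L/2\le t\le2L$, the number of integral points in $\Omega(t)$ is
\[ \mu(\Omega(t))+O\bigl(\eps^{-b}L^{2d-1}+\eta L^{2d}\bigr). \]
\end{Prop}

\begin{proof}
Work in one cell, and tile $H_\Delta$ by fundamental parallelepipeds of $\Lambda_\Delta$. Only parallelepipeds that meet both $\Omega(t)$ and its complement contribute to the error. By Lemma \ref{lem:cells}, they lie in a ball of radius $CL$.

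Some of them meet the frontier of the set $U\cap\{\min_e|z_e|\ge\eps L\}$. This frontier lies in a real algebraic hypersurface of bounded degree. In a ball of radius $CL$, a bounded neighborhood of such a hypersurface has volume $O(L^{2d-1})$ \cite{Won}. Summing over cells gives the first error term.

The others lie inside that set. Across one of them, the side vectors change by $O(1)$. So the triangles change by affine maps whose linear parts are within $C\eps^{-2}L^{-1}$ of the identity. By Proposition \ref{prop:approx}(2), $\mathcal F$ changes by a factor $1+O(\eta)$. Thus these parallelepipeds lie in the shell $|\mathcal F/t-1|\le C\eta$. By homogeneity and Corollary \ref{cor:vol}, the whole shell in $\Q$ has measure $O(\eta L^{2d})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}} Let $N(L)$ be the number of tilings with $\mathcal L(T)\le L$, and let $n(t)$ be the number of integral points in $\Omega(t)$. By Lemma \ref{lem:interp}, every tiling counted by $N(L)$ lies in $\mathcal T(L)$. By Theorem \ref{thm:rare}, all but $O(\eps^aL^{2d})$ of them have $q_T\in\Q$ and $\sys(q_T)\ge\eps L$. For such tilings, Proposition \ref{prop:approx}(1) gives $\mathcal L(T)=\mathcal F(q_T)(1+O(\eta))$. Therefore
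\[ n\bigl((1-C\eta)L\bigr)\le N(L)\le n\bigl((1+C\eta)L\bigr)+O(\eps^aL^{2d}). \]
Corollary \ref{cor:vol} gives $\mu(\Omega(t))=t^{2d}\mu\{\mathcal F\le1\}+O(\eps^aL^{2d})$. With Proposition \ref{prop:thick}, we conclude that
\[ N(L)=L^{2d}\Bigl(\mu\{\mathcal F\le1\}+O\bigl(\eps^a+\eps^{-b}L^{-1}+\eps^{-2}L^{-1/2}\bigr)\Bigr). \]
Taking $\eps=L^{-1/(2b+8)}$ gives a power saving.

\paragraph*{\bf Comparing the constants} Both volumes are finite by Corollary \ref{cor:vol}. They are positive because $\mathcal F$ is continuous and homogeneous. To show that they differ, it suffices for the same reason to find one $q\in\Q$ with $F(q)<F^h(q)$.

Take $q$ on the Riemann surface underlying $\Sigma$, so that $h_q$ is the identity. In a flat chart the hyperbolic metric is $e^{\varphi}|dz|$, and $\varphi$ is not constant. Vary the identity along a smooth vector field $\xi$ supported in the chart. We have $\sum_{u\in\Theta}\langle u,\partial_u\xi\rangle=\frac{|\Theta|}2\operatorname{div}\xi$. So the first variation of $E_1$ is a positive multiple of
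\[ \int e^\varphi\Bigl(\langle\nabla\varphi,\xi\rangle+\tfrac12\operatorname{div}\xi\Bigr)\,dA=\tfrac12\int e^\varphi\langle\nabla\varphi,\xi\rangle\,dA. \]
This is negative when $\xi$ is a suitable cutoff of $-\nabla\varphi$. Hence $F(q)<E_1(h_q)=F^h(q)$. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:harmonic}} For $k=6$ we have $2d=28g-28+4p$, so the asymptotic formulas are cases of Theorem \ref{thm:general}.

Suppose $q_T\in\Q$ and $\sys(q_T)$ is large. By Lemma \ref{lem:discs}, every ball of radius $3$ lies in an embedded disc or cone. There $T$ looks like the standard triangulation of the plane, or of a cone whose apex has degree $5$ or $7$. So $T$ is simplicial. By Theorem \ref{thm:rare}, restricting to simplicial triangulations changes only the error term.

It remains to treat $p\ge6$. Subdividing a one-vertex triangulation regularly and finely enough gives a simplicial triangulation $T_0$ with $P(T_0)=0$. Inside one face of $T_0$, draw $n$ nested triangles. Fill each of the $n$ resulting annuli with six triangles, as in an octahedron with two opposite faces removed. The three innermost vertices have degree $4$, the other new vertices have degree $6$, and the old degrees do not decrease. So the new simplicial triangulation $T_n$ has $P(T_n)=6$. Sending all new vertices to one point shows that $\ell_\Sigma(T_n)$ is bounded independently of $n$. \qed

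\subsection{Proof of Corollary \ref{cor:random}} Part (1) follows from Theorems \ref{thm:main} and \ref{thm:rare} and the previous subsection.

For (2), consider the measures
\[ L^{-2d}\sum_{\ell_\Sigma(T)\le L}\delta_{L^{-1}\cdot q_T}. \]
The set $\{F=1\}$ is null by homogeneity. So \eqref{eq:riemann} and Proposition \ref{prop:approx}(1) show that these measures converge, against functions in $C_c(\Q)$, to the restriction of $\mu$ to $\{F\le1\}$. Their total masses converge to $\mu\{F\le1\}$ by Theorem \ref{thm:general}. This gives convergence in law. The number of triangles is a fixed multiple of the area.

For (3), the probability that $\ell^h_\Sigma(T)<(1+\eta)\ell_\Sigma(T)$ is at most
\[ \frac{\#\{T:\ell^h_\Sigma(T)\le(1+\eta)L\}}{\#\{T:\ell_\Sigma(T)\le L\}}\longrightarrow(1+\eta)^{2d}\,\frac{c^h_p(\Sigma)}{c_p(\Sigma)}. \]
The limit is less than $1-\eta$ when $\eta$ is small. \qed

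\end{document}
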